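# Wandering domains near circular coplanar motions in the planetary problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Herman asked whether, when the planetary masses are small, every neighbourhood of circular coplanar Keplerian motion contains a wandering domain. For four or more planets and arbitrary distinct radii, we prove that every such neighbourhood contains one, for an open set of masses accumulating at zero. On this domain the size of the system grows linearly in time. For three planets we construct Arnold diffusion starting arbitrarily close to circular coplanar motion. This holds for suitable fixed mass ratios and every small mass scale $\mu$, in the optimal time $O(1/\mu)$. The proofs use no numerical computation and no genericity hypothesis.

## 1. Introduction

Consider a Sun of mass $1$ and $n$ planets of masses $m_j$, in the plane or in space. The heliocentric positions satisfy
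$$\ddot x_j=-(1+m_j)\frac{x_j}{|x_j|^3}+\sum_{k\ne j}m_k\nabla_xF(x_j,x_k),\qquad F(x,y)=\frac1{|x-y|}-\frac{x\cdot y}{|y|^3}.\tag{1}$$
These equations also make sense when some masses vanish. Semimajor axes $a_j$ and eccentricities $e_j$ refer to the Kepler problem $\ddot x=-x/|x|^3$.

A *circular state* is one in which the Kepler orbits of the planets are circles of distinct radii, lying in one plane and traversed in the same direction. A *wandering domain* is a nonempty open set $O$ such that, for some $t_0$, no solution starting in $O$ lies in $O$ at a time $t\ge t_0$.

For small masses, quasiperiodic motions fill a set of positive measure near the circular states [A, F, CP]. Herman [H] asked whether the non-wandering set of the many-body problem is nevertheless nowhere dense, calling this the oldest open question in dynamical systems. As a more accessible problem, he asked whether every neighbourhood of circular coplanar motion contains wandering domains when $m_j=\mu\tilde m_j$ and $\mu$ is small. This is Conjecture 3 in [CFG1]; see also [FGKR, Conjecture 1.2].

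### Previous results

- Clarke, Fejoz and Guardia proved Arnold diffusion in the spatial problem with three planets [CFG1], including a drift of a semimajor axis [CFG2]. Their planets are widely separated and the inner two are highly inclined. They also proved a weak form of Herman's planetary conjecture, for non-recurrent orbits of truncated secular systems.
- Féjoz, Guardia, Kaloshin and Roldán [FGKR], and Guardia, Kaloshin, Martín and Roldán [GKMR], obtained a drift of eccentricity along mean motion resonances in the restricted problem. There Jupiter's mass is fixed, the eccentricity is already large, and the hypotheses are checked numerically.
- In the full three-body problem, Capiński and Gidea [CG] gave a computer-assisted proof of diffusion, and Guardia and Paradela [GP] constructed blenders. Neither result concerns the small-mass limit near circular states.
- Baldomá, Giralt and Guardia [BGG], motivated by Herman's question, found horseshoes and Newhouse domains near circular coorbital motions of the restricted problem. These motions are bounded.

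To my knowledge, no previous result gives a solution that starts arbitrarily close to a circular state, with arbitrarily small masses, and escapes.

### New results

**Theorem 1.** *Let $n\ge4$, and let $\mathcal N$ be any neighbourhood of any circular state, in the planar or the spatial problem. There is an open set $\mathcal M\subset(0,\infty)^n$, with $0$ in its closure, such that $\mathcal N$ contains a wandering domain $O$ whenever $(m_1,\dots,m_n)\in\mathcal M$. For some $c,t_0>0$, every solution starting in $O$ exists on $[0,t_0]$ and satisfies*
$$\max_j|x_j(t)|\ge ct$$
*for $t\ge t_0$, as long as it exists.*

*With a suitable numbering of the planets, $\mathcal M$ contains all masses obtained by taking sufficiently small, in this order, $m_2/m_1$, then $m_1$, then $m_4$, then the remaining masses.*

Say that a Kepler ellipse with elements $(a,e)$ is *separated* from the circle of radius $R$ if
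$$\text{(I)}\quad R^3<\frac{a^3(1-e)^3}{1+e}\qquad\text{or}\qquad\text{(II)}\quad R^3>\frac{a^3(1+e)^3}{1-e}.$$
In case (I) the circular orbit is inside the ellipse and always has the greater angular velocity. In case (II) it is outside and always has the smaller one. Separation holds for small $e$ if $a\neq R$, and for any given $e<1$ if $a/R$ is large.

**Theorem 2.** *Let $R_1,R_2,R_3$ be distinct, and let the ellipse $(R_3,e_*)$, with $0<e_*<1$, be separated from the circles of radii $R_1$ and $R_2$. Let $\delta>0$. For every sufficiently small $\eta>0$ there are $c,C>0$ with the following property. For all $0\le\zeta\le c$ and $0<\mu\le c$, the planar problem with three planets of masses $(\mu,\eta\mu,\zeta\mu)$ has a solution on an interval $[0,t_1]$, with $t_1\le C/\mu$, such that*
$$e_3(0)<\delta,\qquad e_3(t_1)>e_*,$$
*while $e_1,e_2<\delta$ and $|a_j-R_j|<\delta$ for $j=1,2,3$ throughout.*

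The order $1/\mu$ is optimal, since eccentricities change at a rate $O(\mu)$ in this region.

Theorem 1 answers Herman's planetary question for hierarchical masses. It does not settle it for all masses: $\mathcal M$ depends on $\mathcal N$, and we do not show that it contains a segment with fixed mass ratios ending at $0$. The cases of two and three planets remain open, as does the global question.

### The mechanism

Planet 3 sits at a saddle of a resonance with planet 1. A weaker resonance with planet 2 exerts a torque on it. Precession would eventually reverse this torque. However, planets 1 and 2 librate in a resonance of their own, and this lets planet 3 hop to a neighbouring saddle before the reversal. Its eccentricity therefore grows until its orbit meets that of planet 4. Finitely many flybys of planet 4 then eject it. The nondegeneracy conditions for the resonances all follow from one positivity property (Lemma 3).

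Resonant pumping followed by close encounters is Wisdom's scenario for the Kirkwood gaps [Wi]. Steering slow variables by switching between hyperbolic orbits is an idea from [GT, BG], and our shadowing argument is of Ważewski type. Collision chains go back to Poincaré, and Bolotin [B] used them to change the Jacobi constant in the elliptic restricted problem. Our escape criterion is in the spirit of Marchal and Saari [MS]. We prove the versions we need.

We identify the plane with $\mathbb C$. Planets revolve counterclockwise.

## 2. Positivity of the resonant harmonics

**Lemma 3.** *Let $x(\ell)$ be a Kepler ellipse with $0<e<1$, parametrized by mean anomaly, with perihelion on the positive real axis. Suppose it is separated from the circle of radius $R$, and $(a/R)^{3/2}=P/Q$ in lowest terms with $Q\ge2$. Then*
$$\frac1{2\pi Q}\int_0^{2\pi Q}F\big(x(\ell),R\,\mathrm e^{i(P\ell-\sigma)/Q}\big)\,d\ell=c_0+\sum_{h\ge1}c_h\cos h(\sigma-\sigma_*),$$
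*where $c_h>0$ for all $h\ge1$. Here $\sigma_*=0$ in case (I) and $\sigma_*=(P-Q)\pi$ in case (II). Moreover $c_1\ge c\,e^{|P-Q|}$ for small $e$, with $c>0$.*

In particular this function is even about $\sigma_*$, which is its only global maximum modulo $2\pi$ and is nondegenerate.

*Proof.* Write $x=r\mathrm e^{if}$. Since $|1-z|^{-1}=(1-z)^{-1/2}(1-\bar z)^{-1/2}$, the inverse distance is an absolutely convergent series, with nonnegative coefficients, in the terms
$$r^\nu \exp\big(im(f-(P\ell-\sigma)/Q)\big),\qquad |m|\le l,$$
where $\nu=-l-1$ in case (I) and $\nu=l$ in case (II). The coefficients with $|m|=l$ are positive. Only terms with $m=hQ$ have nonzero mean. The indirect term of $F$ has $m=\pm1$, so it has mean zero.

It remains to find, for $m=hQ$, $k=hP$ and $h\ge1$, the sign of the Hansen coefficient
$$\frac1{2\pi}\int_0^{2\pi}r^\nu \mathrm e^{i(mf-k\ell)}\,d\ell .$$
Let $E$ be the eccentric anomaly, $z=\mathrm e^{iE}$, and $\beta=e/(1+\sqrt{1-e^2})$. Then
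$$\frac ra=\frac{(1-\beta z)(1-\beta/z)}{1+\beta^2},\qquad \mathrm e^{if}=z\,\frac{1-\beta/z}{1-\beta z},\qquad \ell=E-e\sin E,\qquad d\ell=\frac ra\,dE.$$
In case (I) the coefficient is a positive multiple of the mean, over $|z|=1$, of
$$\Phi(z)=z^{-(k-m)}(1-\beta z)^{-(l+m)}(1-\beta/z)^{-(l-m)}\exp\big(\tfrac{ke}2(z-1/z)\big).$$
In case (II), replace $z$ by $-1/z$. The coefficient is then $(-1)^{m-k}$ times a positive multiple of the mean of
$$\Phi(z)=z^{-(m-k)}(1+\beta z)^{l+1+m}(1+\beta/z)^{l+1-m}\exp\big(\tfrac{ke}2(z-1/z)\big).$$
We show that these means are positive by moving to a contour on which $\Phi>0$, as is classical for Bessel functions.

Put $z=\mathrm e^{\xi+i\theta}$ with $\xi\ge0$ and $0<\theta<\pi$, and normalize $\arg\Phi(1)=0$. The modulus of each factor of $\Phi$ is nonincreasing in $\theta$, and that of the second has negative derivative. By the Cauchy–Riemann equations, $\partial_\xi\arg\Phi>0$.

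Separation says that $mf-k\ell$ is strictly decreasing in case (I) and strictly increasing in case (II). Our substitution reverses the circle, so in both cases $\arg\Phi<0$ at $\xi=0$. The exponential factor gives $\arg\Phi\to+\infty$ as $\xi\to\infty$. Thus $\arg\Phi=0$ on a smooth graph $\xi=\xi(\theta)>0$. Cauchy's theorem gives
$$\operatorname{Re}\int_{\theta_1}^{\theta_2}\Phi(\mathrm e^{i\theta})\,d\theta=\int_{\theta_1}^{\theta_2}\Phi(\mathrm e^{\xi(\theta)+i\theta})\,d\theta+b(\theta_1)-b(\theta_2),$$
where $b(\theta)=\int_0^{\xi(\theta)}\operatorname{Im}\Phi(\mathrm e^{\xi+i\theta})\,d\xi$.

As $\theta\to\pi$, we have $b(\theta)\to0$ by dominated convergence: $\Phi$ is real on the negative axis and decays exponentially near it.

On the positive axis, $\Phi$ is positive and tends to $+\infty$ at the right end of $[1,1/\beta)$ in case (I), and of $[1,\infty)$ in case (II). Choose $\mathrm e^{\xi_1}$ in this interval with $\Phi'>0$. Then $\arg\Phi(\mathrm e^{\xi_1+i\theta})>0$ for small $\theta>0$, so $\xi(\theta)<\xi_1$. Hence $b(\theta)\to0$ as $\theta\to0$.

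The mean of $\Phi$ is therefore $\pi^{-1}\int_0^\pi\Phi(\mathrm e^{\xi(\theta)+i\theta})\,d\theta>0$.

Finally, set $z=Z/\beta$ and let $e\to0$. The mean of $\beta^{-|k-m|}\Phi$ tends to the coefficient of $Z^{|k-m|}$ in $(1-Z)^{-(l+m)}\mathrm e^{kZ}$ or in $(1+Z)^{l+1+m}\mathrm e^{kZ}$. This is positive, which gives the bound on $c_1$. ∎

## 3. Proof of Theorem 2

### 3.1. Resonances and parameters

Put $e_-=\min(\delta,e_*)/4$, and take $e_+>e_*$ for which separation still holds. We describe the ellipses of semimajor axis $R_3$ by $\Gamma=\sqrt{R_3}\,(1-\sqrt{1-e^2})$. Let $J$ be the $\Gamma$-interval corresponding to $[e_-,e_+]$.

Set $\omega_3=R_3^{-3/2}$. We choose $\omega_2$ and then $\omega_1$ so that the radii $\omega_j^{-2/3}$ are within $\delta/2$ of $R_j$ and separation persists.

First take $\omega_2/\omega_3=P/Q$ in lowest terms, with $Q\ge20$. Let $W(\cdot,\Gamma)$ be the corresponding function of Lemma 3, translated to have its maximum at $0$. Primes on such functions denote derivatives in the angle. There is $\kappa>0$ with
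$$W''\le-\kappa\quad\text{on }[-\kappa,\kappa]\times J.\tag2$$

Next take $\omega_1/\omega_2=N/M$, where $N,M$ are primes not dividing $PQ$, with
$$N>2\pi Q/\kappa,\qquad d:=|N-M|\ge3.$$
This is possible because ratios of large primes are dense. Then $\omega_1/\omega_3=NP/(MQ)$ is in lowest terms. Let $V(\cdot,\Gamma)$ be the corresponding function of Lemma 3, again with its maximum at $0$.

The remaining parameters are chosen in this order: a small $\eta$; a number $\tau_*$, defined in §3.4; a small $r$; and a small $e_0$. We then allow any $\zeta$ and $\varepsilon=\sqrt\mu$ with
$$0\le\zeta\le e_0^{d+1},\qquad 0<\varepsilon\le e_0^{d+1}.$$
The symbol $o(1)$ refers to $e_0\to0$, uniformly in $\zeta$ and $\varepsilon$. Implied constants may depend on $\eta$ and $\tau_*$, except in $O(\eta)$ and $O(\eta^2)$. We use the times $s=\varepsilon t$ and $\tau=\mu t$. A prime on a dynamical variable means $d/ds$.

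### 3.2. Averaging

Let $\lambda_j$ and $\varpi_j$ be the mean longitude and the longitude of perihelion. Put
$$L_j=\sqrt{a_j},\qquad \Gamma_j=L_j\Big(1-\sqrt{1-e_j^2}\Big),\qquad w_j=\sqrt{\Gamma_j}\,\mathrm e^{i\varpi_j}.$$
The position $x_j$ is real-analytic in the Poincaré variables $(L_j,\lambda_j,w_j)$. Write $(\tilde m_1,\tilde m_2,\tilde m_3)=(1,\eta,\zeta)$ and
$$\theta_j=\lambda_j-\omega_jt,\qquad \nu_j=L_j^{-3}-\omega_j,\qquad \mathcal R_j=\frac{\tilde m_j}{|x_j|}+\sum_{k\ne j}\tilde m_kF(x_j,x_k).$$
Equation (1) becomes
$$\dot L_j=\mu\,\partial_{\theta_j}\mathcal R_j,\qquad \dot\theta_j=\nu_j-\mu\,\partial_{L_j}\mathcal R_j,\qquad \dot w_j=i\mu\,\partial_{\bar w_j}\mathcal R_j .$$
We work where $\nu=O(\varepsilon)$, $w_1,w_2$ are small, and $\Gamma_3\in J$. There the right sides are smooth and periodic in $t$.

Let $\langle f\rangle$ be the mean of $f$ in $t$, and let $\mathcal If$ be the primitive of $f-\langle f\rangle$ with mean zero. For $f=\partial_{\theta_j}\mathcal R_j$, put $\chi_j=\mathcal If-\nu\cdot\partial_\theta\mathcal I^2f$. This function has mean zero, and along solutions $\dot\chi_j=f-\langle f\rangle+O(\mu)$. Replace $L_j,\theta_j,w_j$ by
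$$L_j-\mu\chi_j,\qquad \theta_j+\mu\,\mathcal I\big(3L_j^{-4}\chi_j+\partial_{L_j}\mathcal R_j\big),\qquad w_j-i\mu\,\mathcal I\partial_{\bar w_j}\mathcal R_j .$$
This change is $O(\mu)$-close to the identity in $C^1$. Keeping the same letters, we obtain
$$\begin{aligned}\dot L_j&=\mu\,\partial_{\theta_j}\langle\mathcal R_j\rangle+O(\varepsilon^4),\\ \dot\theta_j&=\nu_j-\mu\,\partial_{L_j}\langle\mathcal R_j\rangle+O(\varepsilon^3),\\ \dot w_j&=i\mu\,\partial_{\bar w_j}\langle\mathcal R_j\rangle+O(\varepsilon^3).\end{aligned}\tag3$$
Let $F_{jk}(\theta,w)$ be $\langle F(x_j,x_k)\rangle$ evaluated at $\nu=0$. It is symmetric in $j,k$, because for Kepler motions $\langle x_j\cdot x_k/|x_k|^3\rangle=\langle\dot x_j\cdot\dot x_k\rangle$.

### 3.3. The libration of planets 1 and 2

In this subsection $w=(w_1,w_2)$. The averaged interaction of planets 1 and 2 depends on $\theta$ only through $N\theta_2-M\theta_1$. By rotation invariance, its $h$-th harmonic in this angle vanishes to order at least $|h|d$ at $w=0$.

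The harmonic $h=0$ of $F_{12}$ has the classical Laplace–Lagrange expansion [MD, Chapter 7]
$$\text{const}+\alpha_1|w_1|^2+\alpha_2|w_2|^2+2\alpha\operatorname{Re}(w_1\bar w_2)+O(|w|^4),$$
with $\alpha_1,\alpha_2>0$ and $\alpha$ real. Denote the sum of the other harmonics by $F^{\rm res}$. For small $\eta$, the matrix
$$A=\begin{pmatrix}\eta\alpha_1&\eta\alpha\\ \alpha&\alpha_2\end{pmatrix}$$
has a real eigenvalue $g$ with an eigenvector $w_*$ close to $(0,1)$.

Pass to a slowly rotating frame, replacing every $\theta_j$ by $\theta_j-g\tau$ and every $w_j$ by $\mathrm e^{-ig\tau}w_j$. The averaged functions are unchanged. If $w(0)=e_0w_*$, then (3) gives $dw/d\tau=i(A-g)w+O(e_0^2)$ while $w=O(e_0)$. By Gronwall's inequality, for $\tau\le\tau_*$,
$$w=e_0w_*+O(e_0^2),\qquad w'=O(\varepsilon e_0^2).\tag4$$

Put $k_j=3\omega_j^{4/3}$ and $K=M^2k_1+N^2k_2/\eta$. Apply the last assertion of Lemma 3 to planet 2 and the circle of planet 1. It shows that the degree $d$ part of the first harmonic of $F^{\rm res}$ is nonzero at $(0,1)$, hence at $w_*$. So, with $\psi=N\theta_2-M\theta_1-\text{const}$,
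$$K\eta F^{\rm res}=-\Omega^2\cos\psi+O(e_0^{d+1}),\qquad \Omega^2=c\,e_0^d,\quad c>0.\tag5$$
The same estimate holds for the derivative in $\psi$. Note that $\varepsilon\ll\Omega\ll e_0$.

For $j=1,2$, let $S_j$ be the mean over $\theta$ of $\langle\mathcal R_j\rangle$ at $\zeta=0$. Define
$$y_j=\nu_j/\varepsilon-\varepsilon(\partial_{L_j}S_j+g)\quad(j=1,2),\qquad y_3=\nu_3/\varepsilon .$$
Let $\psi^0$ be the periodic solution of $\ddot\psi=-\sin\psi$ that starts at rest at $\pi/2$.

**Lemma 4.** *Start with $w=e_0w_*$, $y_1=y_2=0$ and $\psi=\pi/2$. As long as $\tau\le\tau_*$, $\Gamma_3\in J$, and $|y_3|$ is below a given constant, we have (4), $y_1,y_2=O(\Omega)$, and*
$$\psi=\psi^0(\vartheta)+o(1),\qquad \vartheta(0)=0,\qquad \vartheta'=\Omega\,(1+o(1)).$$
*The phase $\vartheta$ depends continuously on the solution. If $\zeta=0$, the conditions on planet 3 are unnecessary.*

*Proof.* Assume provisionally that $|y_1|,|y_2|\le e_0$. Put $\Pi=\eta F^{\rm res}+\zeta(F_{13}+\eta F_{23})$. From (3),
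$$\theta_j'=y_j+O(\varepsilon e_0^d),\qquad \tilde m_jy_j'=-k_j\partial_{\theta_j}\Pi+O(\varepsilon e_0^d)\qquad(j=1,2),$$
$$\theta_3'=y_3+O(\varepsilon),\qquad y_3'=-k_3\partial_{\theta_3}(F_{13}+\eta F_{23})+O(\varepsilon),\qquad w_3'=O(\varepsilon).\tag6$$
Consider
$$E=\sum_{j=1}^3\frac{\tilde m_jy_j^2}{2k_j}+\Pi,\qquad I=\sum_{j=1}^3\frac{\tilde m_j\omega_jy_j}{k_j}.$$
The main terms cancel in $E'$. By (4) and $\partial_w\Pi=O(e_0^{d-1})$, what remains is $O(\varepsilon e_0^{d+1})$. Since $\sum\omega_j\partial_{\theta_j}\Pi=0$, we also have $I'=O(\varepsilon e_0^d)$. Integrating from the given initial data, we get $E=O(e_0^{d+1})$ and $I=O(e_0^d)$ for $s\le\tau_*/\varepsilon$.

The bound on $E$ gives $y_1,y_2=O(\Omega)$, which justifies the provisional assumption. Put $Y=Ny_2-My_1$. The bound on $I$ gives
$$y_1=-Mk_1Y/K+o(\Omega),\qquad y_2=Nk_2Y/(\eta K)+o(\Omega).$$
Substituting in $E$ and using (5), we find $Y^2/2-\Omega^2\cos\psi=o(\Omega^2)$. Also
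$$\psi'=Y+o(\Omega),\qquad Y'=-\Omega^2\sin\psi+o(\Omega^2).$$
Thus $(\psi,Y/\Omega)$ stays $o(1)$-close to the orbit of $\psi^0$, and in the time $\Omega s$ it obeys the pendulum equation up to $o(1)$. Let $\vartheta$ be the lifted time coordinate of the nearest point of that orbit. ∎

### 3.4. A reference trajectory for planet 3

Write $\Gamma=\Gamma_3$, and introduce the real variables
$$\sigma=NP\theta_3-MQ\theta_1-(NP-MQ)\varpi_3+\text{const},\qquad p=NPy_3,$$
$$\varphi=Q(N-M)\varpi_3+\text{const},\qquad z=\varphi-Q\psi .$$
The resonant angle with planet 2 is $P\theta_3-Q\theta_2-(P-Q)\varpi_3$, which equals $(\sigma+z)/N$ up to a constant. We can therefore choose the constants so that, in $C^1$,
$$F_{13}+\eta F_{23}=V(\sigma,\Gamma)+\eta W\big((\sigma+z)/N,\Gamma\big)+O(e_0).$$
Let $U(\sigma,z,\Gamma)=k_3N^2P^2(V+\eta W)$, with these arguments. While Lemma 4 applies, (3) and (6) give
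$$\sigma'=p+o(1),\qquad p'=-\partial_\sigma U+o(1),\qquad z'=o(1),\qquad\Gamma'=o(1).\tag7$$
They also give $d(\Gamma,\varphi)/d\tau=X(\sigma,z,\Gamma)+o(1)$, where
$$X=\Big((NP-MQ)V'+\eta(P-Q)W',\ \ Q(N-M)\big(\partial_\Gamma(V+\eta W)-g\big)\Big).\tag8$$

By Lemma 3, for small $\eta$ the potential $U$ has nondegenerate maxima $\sigma_j(z,\Gamma)=2\pi j+O(\eta)$, $j\in\mathbb Z$. Outside fixed small neighbourhoods of these points, $U$ is lower than all these maxima by a fixed amount.

Let $X_j(\Gamma,\varphi)$ be the mean of $X(\sigma_j(z,\Gamma),z,\Gamma)$ over one period of $z=\varphi-Q\psi^0$. At $\sigma_j$ we have $V'=-\eta W'/N$. Hence, with $b=2\pi j+\varphi$, the first component of $X_j$ is
$$\eta Q\Big(\frac MN-1\Big)\operatorname{mean}W'\Big(\frac{b-Q\psi^0}N\Big)+O(\eta^2).$$
Since $W'$ is odd and $\psi^0$ is symmetrically distributed, this mean equals
$$\frac12\operatorname{mean}\Big[W'\Big(\frac{Q\psi^0+b}N\Big)-W'\Big(\frac{Q\psi^0-b}N\Big)\Big].$$
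By (2), for $\pi\le|b|\le5\pi$ it has the sign of $-b$ and modulus at least $\kappa\pi/N$. Let $\varsigma=\operatorname{sign}(N-M)$. For small $\eta$, the first component of $X_j$ is thus bounded below by a positive constant whenever
$$\pi\le\varsigma(2\pi j+\varphi)\le5\pi,\qquad\Gamma\in J.\tag9$$

Define the *reference trajectory* as follows. Start with eccentricity $2e_-$, $j=0$ and $\varphi=3\pi\varsigma$, and follow $X_j$. Whenever $\varsigma(2\pi j+\varphi)$ reaches $\pi$ or $5\pi$, change $j$ by one so that this quantity returns to $3\pi$.

The times between switches are bounded below, and $\Gamma$ increases at a definite rate. After finitely many switches, at a time $\tau_{\rm f}$ that is not a switching time, the eccentricity lies in $(e_*,e_+)$. Stop there and put $\tau_*=\tau_{\rm f}+1$. This trajectory does not depend on $r,e_0,\zeta$ or $\varepsilon$.

### 3.5. Shadowing

Near $\sigma_j$ put
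$$\Lambda=\sqrt{-\partial_\sigma^2U(\sigma_j,z,\Gamma)},\qquad u=p+\Lambda(\sigma-\sigma_j),\qquad v=p-\Lambda(\sigma-\sigma_j).$$
Let $B_j=\{|u|\le2r,\ |v|\le r\}$. In $B_j$, (7) gives
$$u'=\Lambda u+O(r^2)+o(1),\qquad v'=-\Lambda v+O(r^2)+o(1).$$
So solutions leave $B_j$ only through the faces $u=\pm2r$, and do so transversally. Also
$$p^2/2+U(\sigma)-U(\sigma_j)=uv/2+O(r^3).\tag{10}$$

Consider solutions with the initial data of Lemma 4 and the initial $(\Gamma,\varphi)$ of the reference trajectory. To each switching time $\tau_i$ attach the window $[\tau_i,\tau_i+2r]$. Call a solution *admissible* up to a given time if:

- outside the windows it lies in the block $B_j$ prescribed by the reference trajectory;
- throughout, $p^2/2\le\sup U-\inf U+1$.

An admissible solution satisfies
$$|(\Gamma,\varphi)-(\Gamma,\varphi)_{\rm ref}|\le Cr+o(1),\tag{11}$$
with $C$ independent of $r$. Indeed, the windows have total $\tau$-length $O(r)$, and outside them $\sigma=\sigma_j+O(r)$. One libration takes $\tau$-time $O(\varepsilon/\Omega)=o(1)$. By Lemma 4, the mean of (8) over a libration outside the windows is $X_j+O(r)+o(1)$. Gronwall's inequality gives (11). In particular, for small $r$, $\Gamma$ stays in the interior of $J$, so all the estimates remain valid.

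It remains to find a solution admissible up to $\tau_{\rm f}$. An *arc* is a continuous family of solutions parametrized by a compact interval. It *crosses* $B_j$ at time $s$ if all its members are then in $B_j$, and its ends are on opposite faces $u=\pm2r$. Varying the initial $(\sigma,p)$ gives an arc crossing $B_0$ at time $0$.

**Waiting.** Suppose each member of an arc is in $B_j$ at a time that depends continuously on the member and is at most $s_1$. Suppose the two ends then leave through opposite faces by time $s_1$. We claim that a subarc stays in $B_j$ until $s_1$ and crosses $B_j$ at $s_1$.

Stop each member at its exit time or at $s_1$, whichever comes first. By transversality, the stopping time and the stopped value of $u$ are continuous. Take a subarc on which this value is $\pm2r$ at the two ends and strictly between these values in the interior. The interior members stop at $s_1$. By continuity, so do the ends.

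**Hopping.** Suppose the reference trajectory switches from $j$ to $j+1$ at $\tau_i$; the other direction is symmetric. Put $s_a=\tau_i/\varepsilon$ and $s_b=(\tau_i+r)/\varepsilon$. Take an admissible arc crossing $B_j$ at $s_a$.

By the waiting argument, some member stays in $B_j$ until $s_b$. Follow the arc from its end on $u=2r$ to the first such member. All members of this subarc exit through $u=2r$, at times that run continuously from $s_a$ to $s_b$. By Lemma 4, the exit phases $\vartheta$ of its ends differ by $\Omega(r+o(1))/\varepsilon$, which tends to infinity. So some members exit with $\psi=\pi/2+o(1)$ and others with $\psi=-\pi/2+o(1)$.

At exit, evaluate
$$h=p^2/2+U(\sigma)-U(\sigma_{j+1})=U(\sigma_j)-U(\sigma_{j+1})+O(r^2).$$
We have
$$U(\sigma_j)-U(\sigma_{j+1})=k_3N^2P^2\eta\Big[W\Big(\frac{2\pi j+z}N\Big)-W\Big(\frac{2\pi(j+1)+z}N\Big)\Big]+O(\eta^2).$$
Suppose $\psi=\pm\pi/2+o(1)$. By (9), (11) and $Q\ge20$, both numerators have the sign of $-\psi$, and modulus between $3\pi$ and $Q\pi$. By (2), the difference has opposite signs in the two cases, and modulus at least $c\eta$. For small $r$, there is therefore a subarc on which $|h|\le r^2/4$, with $h=\pm r^2/4$ at its two ends.

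For a member of this subarc, freeze $z$ and $\Gamma$ at exit, and follow $\sigma'=p$, $p'=-\partial_\sigma U$. Initially $\sigma>\sigma_j$ and $p\ge r/2$. By the shape of $U$, the frozen orbit travels to the right until it reaches the face $v=r$ of $B_{j+1}$. By (10), it arrives with $u=2h/r+O(r^2)$. The travel time is continuous, and bounded for fixed $r$. A short fixed time later the frozen orbit is in the interior of $B_{j+1}$.

By (7), the true solution is $o(1)$-close to the frozen one during this time. So it too enters $B_{j+1}$, and it respects the bound on $p$. The two ends enter with $u$ close to $\pm r/2$, and leave through opposite faces in bounded time. The waiting argument now gives an admissible arc crossing $B_{j+1}$ at the end of the window.

Alternating these two steps gives a solution admissible up to $\tau_{\rm f}$. By (11), its eccentricity $e_3$ goes from below $\delta$ to above $e_*$. Throughout, $\nu=O(\varepsilon)$ and $e_1,e_2=O(e_0)$. This proves Theorem 2, with $C=\tau_{\rm f}$ and $c=e_0^{2d+2}$. ∎

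## 4. Keplerian collision chains

Let $y(t)$ be a Kepler motion on an ellipse $\mathcal E$, with eccentricity in $(0,1/10]$, angular momentum $G_0>0$ and period $T_0$. Write $\dot y_A$ for its velocity at $A\in\mathcal E$.

A *state* is a pair $(A,u)$, where $A\in\mathcal E$ and $u>0$ is a speed relative to $y$. Call it *slow* if $u^2|A|<1/4$, and *escaping* if $(|\dot y_A|+u)^2|A|>2$. The transverse component of $\dot y_A$ is at least $(0.9/|A|)^{1/2}$. Hence every non-escaping state is slow, and every orbit launched from a slow state has angular momentum $G>0$.

Launch a particle from $A$ with velocity $\dot y_A+v$, where $|v|=u$. As a function of the polar angle $\Delta$ measured from $A$, the difference between the inverse radii of the two conics is
$$(G^{-2}-G_0^{-2})(1-\cos\Delta)+q\sin\Delta,\tag{12}$$
where $q=0$ exactly when $v$ is parallel to $\dot y_A$. Suppose $q\ne0$ and the new orbit is an ellipse with $G>0$. Then it meets $\mathcal E$ at exactly one other point $B$, transversally, with some relative speed $u'$. We call $(A,u)\mapsto(B,u')$ a *transfer*. For now we ignore timing.

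**Lemma 5.** *Every state leads to an escaping state after finitely many transfers.*

*Proof.* A Kepler orbit with eccentricity vector $\mathbf e$ satisfies $\dot x=i(\hat x+\mathbf e)/G$ and $\mathbf e\cdot\hat x=G^2/|x|-1$, where $\hat x=x/|x|$. At a common point of the two conics, these identities give
$$u^2+\frac{2(G-G_0)^2}{GG_0\,|x|}=\Big|\frac{\mathbf e}G-\frac{\mathbf e_0}{G_0}\Big|^2-\Big(\frac1G-\frac1{G_0}\Big)^2.$$
The right side is the same at $A$ and $B$. Therefore
$$u'^2-u^2=\frac{2(G-G_0)^2}{GG_0}\Big(\frac1{|A|}-\frac1{|B|}\Big).\tag{13}$$

Suppose no escaping state is reachable. From a non-escaping state we can transfer to any prescribed $B\ne A$. Indeed, for fixed $\Delta\in(0,2\pi)$, (12) has opposite signs at the two tangential directions of $v$. So it vanishes at an intermediate direction, and the resulting orbit is elliptic.

Go repeatedly from perihelion to true anomaly $\pi/2$, then to aphelion, then back to perihelion. On the third leg $\Delta=\pi$, so $G=G_0$ and $u$ is unchanged. On the first two legs $u$ does not decrease, by (13).

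On the first leg $q=G_0^{-2}-G^{-2}$. So $G\to G_0$ would force $q\to0$, and hence $u\to0$. As $u$ never decreases, the gain in (13) on this leg is bounded below. Thus $u\to\infty$, a contradiction. ∎

Now launch the particle at a time when $y=A$. Let $\gamma^\alpha$ be the orbit with initial relative velocity $\mathrm e^{i\alpha}v$. A later collision of $\gamma^0$ with $y$ is *transversal* if, at the collision time,
$$\partial_\alpha\gamma^\alpha|_{\alpha=0}\wedge(\dot\gamma^0-\dot y)\ne0 .$$

**Lemma 6.** *Let $(A,u)$ be slow. Among the directions that give transfers, there is a dense set for which the next collision with $y$ is at $B$ and is transversal. There is also a dense set for which it is at $A$ and is transversal.*

*Proof.* Let $T$ be the period of the particle, and $\varrho=T/T_0$. Let $t_B$ and $t_B^0$ be the first travel times from $A$ to $B$ of the particle and of $y$. Put $D=(t_B-t_B^0)/T_0$. These quantities are analytic in the direction $\alpha$. Since $v$ is not tangential, $d\varrho/d\alpha\ne0$, so $\varrho$ is a local coordinate. A collision at $B$ after $j\geq0$ full revolutions occurs exactly when $D+j\varrho\in\mathbb Z$.

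We first show that $D+j\varrho$ is nonconstant on every interval, for every $j\in\mathbb Z$. Rotate $v$ towards $-\dot y_A$. The particle's speed decreases, so all these directions give transfers. At the limiting direction $\alpha_0$ we have $G<G_0$ and $d\varrho/d\alpha=0$, and $q$ has a simple zero. By (12), the small signed angle $\Delta$ from $A$ to $B$ also has a simple zero. Hence, as $\alpha\to\alpha_0$ from one side,
$$T_0(D+j\varrho)=\text{const}+|A|^2(G^{-1}-G_0^{-1})\Delta+O\big((\alpha-\alpha_0)^2\big).$$
This is nonconstant, and analyticity proves the claim.

*Collisions at $B$.* Take the launch time to be $0$. Differentiating $\gamma^\alpha(t_B+jT)=y(t_B^0)$ gives
$$\partial_\alpha\gamma\wedge(\dot\gamma-\dot y)=T_0\,\frac{d(D+j\varrho)}{d\alpha}\ \dot\gamma\wedge\dot y .$$
On a given small compact interval of directions, this is nonzero for all $j$ beyond some $j_0$. By the claim, we can shrink the interval so that no collision at $B$ has $j\le j_0$. For large $j$, some direction in it has $D+j\varrho\in\mathbb Z$. The first collision at $B$ in this direction is transversal. It is not preceded by a collision at $A$: that would make the joint motion periodic and produce an earlier collision at $B$.

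*Collisions at $A$.* Let $\varrho=a/b$ in lowest terms. There is a collision at $A$ after $b$ revolutions. It is transversal, since $\partial_\alpha\gamma=-b\,(dT/d\alpha)\,\dot\gamma$. If $bD(a/b)\notin\mathbb Z$, there is no collision at $B$.

Suppose that $bD(a/b)\in\mathbb Z$ for all rationals in some interval. Then the difference quotients $b\,[D((a+1)/b)-D(a/b)]$ are integers. Letting $b\to\infty$ shows that $dD/d\varrho$ is a constant integer. This contradicts the claim. ∎

Let $x_1,x_2$ be two further elliptic Kepler motions. Assume their ellipses are disjoint from $\mathcal E$ and their periods are irrational multiples of $T_0$.

**Proposition 7.** *Let $\gamma_0$ be an elliptic Kepler motion whose ellipse is disjoint from those of $x_1,x_2$. Suppose it meets $y$ at time $0$ in a slow state. Then there are times $0=t_1<\dots<t_K<t_{K+1}=\infty$ and Kepler arcs $\gamma_l$, running from $t_l$ to $t_{l+1}$, such that:*

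1. *at time $t_l$, for $l\le K$, the arcs $\gamma_{l-1}$ and $\gamma_l$ meet $y$ with relative velocities $v_-,v_+$ satisfying $|v_+|=|v_-|$ and $v_+\ne\pm v_-$;*
2. *the collisions at $t_2,\dots,t_K$ are transversal;*
3. *$\gamma_1,\dots,\gamma_K$ have no other collision with the Sun, $y$, $x_1$ or $x_2$;*
4. *$\gamma_K$ is hyperbolic.*

*Proof.* The set of states from which an escaping state can be reached in at most $l$ transfers is open. By Lemmas 5 and 6, we can therefore reach an escaping state through actual transversal collisions. At each step we can avoid the two directions $\pm v_-$. We finish with a nonradial hyperbola. This route has all the required properties, except that it may hit $x_1$ or $x_2$.

The route meets their ellipses at only finitely many times. So only finitely many delays, modulo the period of $x_j$, cause a collision with $x_j$.

By Lemma 6, choose two different directions, close to the incoming direction of $\gamma_0$, that give transversal returns to the initial point. Their ellipses avoid those of $x_1,x_2$. By density we can choose them so that (1) holds at all the new junctions. Perform these two returns, one after the other, $k$ times before starting the route. This delays the route by $kbT_0$, for a fixed integer $b\ge1$. These delays are distinct modulo the period of each $x_j$, so all but finitely many $k$ work. ∎

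## 5. Following a chain

Consider a sequence of solutions for the Sun and three planets, with positive masses tending to zero. Suppose they converge in $C^1$, on compact time intervals, to the motions $x_1,x_2,y$ of Proposition 7. Let $m$ be the mass of the planet converging to $y$. Add a massless particle, and let $\xi$ be its position relative to that planet. By (1), for small $\xi$,
$$\ddot\xi=-m\xi/|\xi|^3+O(|\xi|),\tag{14}$$
uniformly along the sequence. Put $\rho=\sqrt m$ and $c=\xi\wedge\dot\xi$.

Fix a small $\bar t>0$. Suppose the particle is close to $\gamma_{l-1}$, in position and velocity, at time $t_l-\bar t$. Write $u=|v_-|$. The energy $h=|\dot\xi|^2/2-m/|\xi|$ satisfies $\dot h=O(|\xi||\dot\xi|)$, and $|\xi|^2|\dot\xi|^2=2h|\xi|^2+2m|\xi|$. So $h$ stays close to $u^2/2$ during the encounter, and
$$\frac{d^2}{dt^2}\frac{|\xi|^2}2=2h+\frac m{|\xi|}+O(|\xi|^2)\ge\frac{u^2}2.\tag{15}$$

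Let $t_{\rm s}$ be the first time at which $|\xi|=\rho$ or $\xi\cdot\dot\xi=0$. By (15), it depends continuously on the solution, and before it $|\xi|^2\ge\rho^2+u^2(t-t_{\rm s})^2/2$. The planet's total impulse up to $t_{\rm s}$ is therefore $O(m/\rho)$, which tends to zero. So up to $t_{\rm s}$ the motion is asymptotically Keplerian about the Sun.

A *beam at $t_l$* is a sequence of arcs of particle solutions such that:

- their states at $t_l-\bar t$ converge uniformly to that of $\gamma_{l-1}$;
- $c(t_{\rm s})/m$ tends to $+\infty$ at one end and to $-\infty$ at the other.

**Lemma 8.** *Given a beam at $t_1$ and a time $t>t_K$, there are members of the beam that have no collision up to time $t$ and whose positions at time $t$ converge to $\gamma_K(t)$.*

*Proof.* Consider a beam at $t_l$ and a compact interval $I\subset\mathbb R\setminus\{0\}$. By continuity there are subarcs on which $b=c(t_{\rm s})/m$ stays in $I$ and takes the two extreme values at the ends. Their members reach $|\xi|=\rho$, since $|c|\ll\rho$. At that moment, which tends to $t_l$,
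$$\dot\xi=v_-+o(1),\qquad \xi/|\xi|=-v_-/u+o(1).$$

By (15), the time spent in $|\xi|\le\rho$ is $O(\rho)$. There $|\xi||\dot\xi|=O(\rho)$. Hence, by (14), both $c$ and the Laplace vector $-ic\dot\xi-m\xi/|\xi|$ change by $O(\rho^3)=o(m)$. In particular $|c|/m$ stays bounded away from zero, so there is no collision.

At exit the velocity $v$ has modulus $u+o(1)$, and $\xi/|\xi|=v/u+o(1)$. Comparing the Laplace vectors at entry and exit gives
$$v=\frac{ibu-1}{ibu+1}\,v_-+o(1).\tag{16}$$
The planet's impulse on the outgoing leg is again $O(m/\rho)$. So the outgoing motion converges, uniformly on the subarc, to the Kepler arc launched from $y(t_l)$ with the relative velocity (16).

The factor in (16) maps $\mathbb R\setminus\{0\}$ diffeomorphically onto the unit circle minus $\{\pm1\}$. By Proposition 7(1), we can choose $I$ so that the limiting arcs are $\gamma_l^\alpha$ with $|\alpha|\le\alpha_1$, for any small $\alpha_1>0$. By Proposition 7(3), the convergence continues up to $t_{l+1}-\bar t$, or up to $t$ if $l=K$.

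If $l<K$, then at its closest approach to $y$ near $t_{l+1}$, the arc $\gamma_l^\alpha$ has
$$c=\alpha\,\partial_\alpha\gamma_l\wedge(\dot\gamma_l-\dot y)+O(\alpha^2).$$
By transversality, the values of $c(t_{\rm s})$ at this encounter, for the two ends of our subarcs, have nonzero limits of opposite signs. Letting $\alpha_1\to0$ sufficiently slowly along the sequence gives a beam at $t_{l+1}$. Induction proves the lemma. ∎

## 6. An escape criterion uniform in the masses

We must exclude a return for all future time, whatever the remaining planets do. The criterion has to be uniform in the masses, because the mass of the ejected planet is chosen last.

**Lemma 9.** *There is $C_n$ with the following property. Let $q_0,\dots,q_n$ be the barycentric positions in a solution with positive masses of sum at most $2$. For a unit vector $\mathbf n$, put $X(t)=\max_iq_i(t)\cdot\mathbf n$. If, for some $t_1>0$,*
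$$\beta:=X(t_1)-X(0)-C_nt_1^{2/3}>0,\tag{17}$$
*then $X(t)\ge X(0)+\beta t/t_1$ for $t\ge t_1$, as long as the solution exists.*

*Proof.* Put $z_i=q_i\cdot\mathbf n$, $\rho=t^{2/3}$, and
$$\Phi(m)=\sum_{k=0}^n\frac{m^2}{m+m_k}.$$
For a nonempty set $I$ of bodies, of total mass $m_I$, define
$$Y_I=\frac1{m_I}\Big(\sum_{i\in I}m_iz_i+\rho\,\Phi(m_I)\Big),\qquad Y=\max_IY_I .$$
Then $X\le Y\le X+(n+1)\rho$. We have $\Phi''(m)=\sum_k2m_k^2/(m+m_k)^3>0$. Keeping only the heaviest body of $I$ in this sum gives
$$\Phi''\ge2c/m_I\quad\text{on }[0,2m_I],\qquad c=\frac1{27(n+1)^2}.$$

Fix $t>0$ and a maximizing set $I$. For every set $I'$, including the empty set,
$$\sum_{k\in I'}m_k(z_k-Y)+\rho\,\Phi(m_{I'})\le0,$$
with equality for $I'=I$. Apply this to $I\setminus\{i\}$ and $I\cup\{j\}$, where $i\in I$ and $j\notin I$. With $m_j'=\min(m_j,m_I)$, we get
$$z_i-z_j\ge\rho\Big[\frac{\Phi(m_I+m_j)-\Phi(m_I)}{m_j}-\frac{\Phi(m_I)-\Phi(m_I-m_i)}{m_i}\Big]\ge c\rho\,\frac{m_i+m_j'}{m_I}.$$
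Since $(m_i+m_j')^2\ge4m_im_j'$,
$$\frac{m_im_j}{m_I|q_i-q_j|^2}\le\frac{\max(m_j,m_I)}{4c^2\rho^2}\le\frac{t^{-4/3}}{2c^2}.$$
Forces within $I$ cancel. Hence $\ddot Y_I(t)\ge-C't^{-4/3}$, where $C'$ depends only on $n$.

Take $C_n>\max(n+1,\,9C'/2)$, and put $Z=Y-C_nt^{2/3}$. At every $t>0$, the continuous function $Z$ is touched from below by a smooth function with positive second derivative. So $Z$ is convex. Also $Z\le X$, $Z(0)=X(0)$, and $Z(t_1)\ge X(0)+\beta$. The conclusion follows. ∎

## 7. Proof of Theorem 1

**Step 1: reduction.** We may assume that $\mathcal N$ is open. Move the circular state within $\mathcal N$ so that its radii $R_j$ give rationally independent mean motions. The Kepler flow is then minimal on the torus of circular states with these radii in the given plane. So there are $\delta>0$ and $t_{\mathcal N}$ such that, for small masses, every planar solution starting with
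$$|a_j-R_j|<\delta,\qquad e_j<\delta\qquad(1\le j\le n)\tag{18}$$
enters $\mathcal N$ before time $t_{\mathcal N}$. We are free to decrease $\delta$.

**Step 2: numbering.** Let $g_1,\dots,g_{n-1}$ be the logarithms of the ratios of consecutive radii, from the inside outwards. Choose $j$ minimizing $2^{-j}g_j$. Then $g_{j-1}\ge g_j/2$ and $g_{j+1}\ge2g_j$, whenever these exist.

Call the outer planet of this pair planet 3, and the inner one planet 4. Number the others arbitrarily. With $b=R_3/R_4$, every other radius is at most $R_4b^{-1/2}$ or at least $R_3b^2$.

The ellipse with $a=R_3$ and $e=1-1/b$ has perihelion $R_4$, and satisfies $1+e<b$. It is therefore separated from all those other circles. At perihelion, its speed $u$ relative to the circular orbit of radius $R_4$ satisfies
$$u^2R_4=(\sqrt{1+e}-1)^2<0.18 .$$

Take $e_*$ slightly larger than $1-1/b$, so that separation persists. Then take $\delta<1/10$ small. We can arrange that:

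- the annuli swept out by the orbits (18) are pairwise disjoint;
- ellipses $(R_3,e)$ with $e\le e_*$ avoid the annuli of planets 1 and 2;
- the perihelion of $(R_3,e_*)$ is closer to the Sun than the annulus of planet 4;
- every collision of such an ellipse with an orbit (18) of planet 4 is slow.

Apply Section 3 with $\zeta=0$, and fix any sufficiently small $\eta$. This fixes $\tau_*$. Planets 1 and 2 are controlled by Lemma 4 on $[0,\tau_*/\mu]$. Planet 3 first reaches eccentricity $e_*$ at a time $t_\mu\le(\tau_*-1)/\mu$.

**Step 3: the other planets.** For now these are massless. Fix $a$ close to $R_j$, $j\ge4$, with $a^{-3/2}/\omega_3$ irrational. Suppose such a planet has elements $(a,\hat e)$ at some time in $[0,\tau_*/\mu]$. We claim that, if $\hat e$ and $e_0$ are small, then on this whole interval, as $\mu\to0$,
$$a(t)=a+o(1),\qquad C^{-1}(\hat e+e_0)\le e(t)+e_0\le C(\hat e+e_0).\tag{19}$$
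Here $C$ does not depend on $\hat e$ or $e_0$.

While the planet stays in a fixed small neighbourhood of its circle, its variables $(L,w)$ are uniformly Lipschitz in $\tau$. So are $w_1$ and $w_2$. Take any uniform limit as $\mu\to0$.

Consider a time $\tau$ at which $L^{-3}/\omega_3$ is irrational. For $k=1,2$, the linear flow with frequencies $(L^{-3},\omega_k)$ is uniquely ergodic. So the limit is differentiable at $\tau$, and its derivative is obtained by averaging each interaction over both mean longitudes. In particular $dL/d\tau=0$ there.

The remaining times lie in countably many level sets of $L$, on each of which $dL/d\tau=0$ almost everywhere. Hence $L$ is constant, and the doubly averaged equation for $w$ holds throughout. By rotation invariance, its right side vanishes at $w=w_1=w_2=0$. Thus $|dw/d\tau|\le C(|w|+e_0)$. Gronwall's inequality gives (19), and shows that the planet does not leave the neighbourhood.

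Choose $\hat e$ small, and then $e_0\ll\hat e$. These planets then satisfy (18) throughout, and their eccentricities are bounded below independently of $\mu$.

**Step 4: a collision.** Fix such an $a$ for planet 4. During its last revolution before $t_\mu$, planet 3 passes through a point at distance $a(1-\hat e)$ from the Sun. At that moment put planet 4 at the same point, at perihelion, with elements $(a,\hat e)$. Both planets are massless, so their motions are well defined. By Step 3, all planets satisfy (18) at time $0$.

Let $t_c\le t_\mu$ be the first time at which planets 3 and 4 meet. Their relative velocity is nonzero, since their semimajor axes differ. Also $t_c\to\infty$ as $\mu\to0$.

Displace the position of planet 3 at time $t_c$ along a short centred segment perpendicular to the relative velocity, keeping its velocity fixed. Flow back to time $0$ to obtain an arc of initial data. For each $\mu$, choose the segment so short, and then $m_*(\mu)\in(0,\mu)$ so small, that the following hold for $0<m_4\le m_*(\mu)$, with the initial data unchanged:

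- All planets other than planet 3 stay within $\mu$ of their previous motions on $[0,\tau_*/\mu]$.
- Every member of the arc is collision-free on $[0,t_c-\mu]$, and stays there within $\mu$ of the previous motion of planet 3.
- The two ends pass planet 4 near time $t_c$ at distance greater than $\sqrt{m_4}$. At closest approach, their values of $\xi\wedge\dot\xi$ have opposite signs and modulus greater than $m_4/\mu$.

Closeness refers to both positions and velocities. All this follows from continuous dependence on a finite time interval.

**Step 5: ejection.** We claim that, for all small $\mu$ and all $0<m_4\le m_*(\mu)$, some member of the arc satisfies (17) before any collision with a massive body. Here the time origin in (17) is placed at $t_c-1$.

If not, take a sequence of counterexamples with $\mu\to0$, and shift $t_c$ to $0$. Along a subsequence, planets 1, 2 and 4 converge to Kepler motions $x_1,x_2,y$, and the incoming planet 3 converges to a Kepler motion $\gamma_0$. By Steps 2 and 3, these satisfy all the hypotheses of Proposition 7. By Step 4, the arcs form a beam at time $0$.

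The last arc $\gamma_K$ of the chain recedes linearly, while all positions at time $-1$ are uniformly bounded. So we can fix a large $t$, and $\mathbf n=\gamma_K(t)/|\gamma_K(t)|$, such that
$$\gamma_K(t)\cdot\mathbf n>X(-1)+C_n(t+1)^{2/3}+1$$
along the subsequence. The barycentre converges to the Sun. Lemma 8 now gives members satisfying (17), a contradiction.

**Step 6: positive masses.** The massless planets $j\ge5$ stay away from the massive bodies and from each other. The initial states for which one of them hits planet 3 are parametrized smoothly by the collision time and velocity. They form a null set in its four-dimensional phase space. An arbitrarily small change of their initial data therefore makes the whole solution collision-free on our finite time interval. By Step 1, this solution passes through $\mathcal N$ before time $t_c-1$.

Absence of collisions on a finite interval and the strict inequality (17) persist under small changes of the masses and of the initial data, including changes out of the plane. So we may give planet 3 and the planets $j\ge5$ any sufficiently small positive masses. We obtain an open set $\mathcal M$ containing the masses described in the theorem. For each of its elements, we obtain a small bounded open set $O\subset\mathcal N$ on which (17) holds uniformly.

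Lemma 9 gives uniform linear growth of $\max_i|q_i|$ for the solutions starting in $O$. Since $\max_i|q_i|\le2\max_j|x_j|$, the growth estimate of Theorem 1 follows. As $O$ is bounded, it is a wandering domain. ∎
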